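\documentclass[11pt]{amsart}
\usepackage{geometry,amssymb}
\newcommand\frg{\mathfrak g}\newcommand\frh{\mathfrak h}\newcommand\frk{\mathfrak k}
\newcommand\frp{\mathfrak p}\newcommand\frt{\mathfrak t}\newcommand\fra{\mathfrak a}
\newcommand\fru{\mathfrak u}\newcommand\frb{\mathfrak b}
\newcommand\cB{\mathcal B}\newcommand\cF{\mathcal F}\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}\newcommand\cL{\mathcal L}\newcommand\cV{\mathcal V}
\newcommand\cP{\mathcal P}\newcommand\cD{\mathcal D}
\newcommand\bR{\mathbb R}\newcommand\bC{\mathbb C}
\newcommand\re{\operatorname{Re}}\newcommand\im{\operatorname{Im}}
\newcommand\conv{\operatorname{conv}}\newcommand\sig{\operatorname{sig}}
\newcommand\supp{\operatorname{supp}}\newcommand\Hom{\operatorname{Hom}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
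\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[The FPP and Salamanca-Riba--Vogan conjectures]{The strong FPP conjecture and the Salamanca-Riba--Vogan conjecture for real reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the strong form of Vogan's fundamental parallelepiped (FPP) conjecture, which locates non-unitarity at level $\frp$, for the real points of every connected reductive group. We also prove the convex hull form of the Dirac inequality, and with it the 1998 conjecture of Salamanca-Riba and Vogan, for every group in the Harish-Chandra class.
\end{abstract}

\maketitle

\section{Introduction}

Two reduction steps have been proposed for the classification of the unitary dual of a real reductive group $G$. Each bounds the infinitesimal character $\Lambda$ of a unitary module, and each has a form that names the $K$-types on which a violation of the bound can be seen. The older one concerns unitarily small (\textit{u-small}) $K$-types.

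\begin{conjecture}[{\cite[Conjecture 5.7]{SV}}]\label{conj-SV}
Let $\pi$ be an irreducible Hermitian $(\frg,K)$-module having a u-small lowest $K$-type of highest weight $\mu$. If $\re\Lambda\notin\lambda_u(\mu)+\conv(W\rho)$, then the form on $\pi$ is indefinite on the u-small $K$-types.
\end{conjecture}

The newer one is Vogan's FPP conjecture. Its strong form reads as follows.

\begin{conjecture}\label{conj-FPP}
Let $\pi$ be a fully supported irreducible Hermitian $(\frg,K)$-module with real dominant infinitesimal character $\Lambda$. If $\langle\Lambda,\beta^\vee\rangle>1$ for some simple root $\beta$, then $\pi$ is not unitary up to level $\frp$.
\end{conjecture}

Here \textit{fully supported} means not cohomologically induced in the weakly good range from a proper $\theta$-stable parabolic subalgebra. The conclusion means that the form is indefinite on the lowest $K$-types $V$ together with the constituents of the modules $V\otimes\frp$.

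Dong and Wong \cite{DW} proved Conjecture \ref{conj-FPP} for complex simple groups, case by case and with computer assistance. Wong \cite{W} proved the FPP conjecture and Conjecture \ref{conj-SV} for $U(p,q)$. Spherical modules were treated in \cite{BC}, and minimal principal series of split exceptional groups in \cite{M}. Davis and Mason-Brown \cite{DMB} proved that the modules in Conjecture \ref{conj-FPP} are non-unitary for all real reductive groups. They find the two signs somewhere in the lowest piece of the Hodge filtration. That piece grows with $\Lambda$, so their theorem gives neither level $\frp$ nor u-small $K$-types.

Our first result extends the theorem of \cite{DW} to real groups. It also applies on the outer faces of the FPP. The support $\supp(\pi)$ and the $\tau$-invariant $\tau(\pi)$ are recalled in Section \ref{sec-support}.

\begin{theorem}\label{thm-A}
Let $G$ be the group of real points of a connected reductive algebraic group. Let $\pi$ be an irreducible Hermitian $(\frg,K)$-module with real dominant infinitesimal character $\Lambda$. Suppose that some $\beta\in\supp(\pi)$ satisfies
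$$\langle\Lambda,\beta^\vee\rangle>1,\qquad\text{or}\qquad\langle\Lambda,\beta^\vee\rangle=1\ \text{ and }\ \beta\notin\tau(\pi).$$
Then for every lowest $K$-type $V$ of $\pi$, some constituent of $V\otimes\frp$ has a copy in $\pi$ whose sign is opposite to that of $V$. In particular, Conjecture \ref{conj-FPP} holds for $G$.
\end{theorem}

The trivial representation shows that the condition $\beta\notin\tau(\pi)$ cannot be dropped. We do not prove Theorem \ref{thm-A} for non-linear covers, because one of our inputs, Theorem \ref{thm-hodge}(a), is quoted from a paper on linear groups. The next two results have no such restriction.

Let $S$ be the spin module of $\frp$. Salamanca-Riba and Vogan proposed in \cite[\S7]{SV} that the ball in Parthasarathy's Dirac inequality can be replaced by a convex hull. We prove this in the form of an identity between signatures, valid for all Hermitian modules.

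\begin{theorem}\label{thm-B}
Let $G$ be in the Harish-Chandra class, and let $\pi$ be an irreducible Hermitian $(\frg,K)$-module with infinitesimal character $\Lambda$. Let $E$ be a $\widetilde K$-type with highest weight $\eta$. If $\re\Lambda\notin\conv(W(\eta+\rho_c))$, then the form on $\Hom_{\widetilde K}(E,\pi\otimes S)$ has as many positive as negative eigenvalues.

In particular, if $\pi$ is unitary and $E$ occurs in $\pi\otimes S$, then $\re\Lambda\in\conv(W(\eta+\rho_c))$.
\end{theorem}

\begin{theorem}\label{thm-C}
Conjecture \ref{conj-SV} holds for every $G$ in the Harish-Chandra class. It is enough that $\pi$ contain a u-small $K$-type, lowest or not.
\end{theorem}

By \cite[Theorem 5.8]{SV}, Theorem \ref{thm-C} implies the main conjecture of that paper \cite[Conjecture 0.6]{SV}. In its notation, cohomological induction is a bijection
$$\Pi_u^{\lambda_u}(G(\lambda_u))\longrightarrow\Pi_u^{\lambda_u}(G)$$
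for every $\lambda_u$. Thus the classification of the unitary dual reduces to that of the unitary modules containing a u-small $K$-type.

\section{Preliminaries}

\subsection{Real reductive groups}
Let $G$ be in the Harish-Chandra class, with Cartan involution $\theta$, maximal compact subgroup $K$ and Cartan decomposition $\frg_0=\frk_0+\frp_0$. Dropping the subscript denotes complexification. Fix an invariant, $\theta$-invariant form that is negative on $\frk_0$ and positive on $\frp_0$, and use it to regard weights as elements of $\frg$. Put $\fru_0=\frk_0+i\frp_0$, and let $U$ be the corresponding compact group of inner automorphisms of $\frg$. It contains $\mathrm{Ad}(K)$.

For a $\theta$-stable Cartan subalgebra $\frh_0=\frt_0+\fra_0$, put $\frh_\bR=i\frt_0+\fra_0\subset i\fru_0$. Write $\Lambda=\re\Lambda+i\im\Lambda$ with both parts in $\frh_\bR$. Orbits of the Weyl group $W$ on $\frh_\bR$ correspond to $U$-orbits on $i\fru_0$. For $\gamma,\xi\in i\fru_0$ set
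$$h_\gamma(\xi)=\max_{u\in U}\langle u\gamma,\xi\rangle .$$
This function of $\xi$ is convex and $U$-invariant. If $\gamma\in\frh_\bR$, its restriction to $\frh_\bR$ is the support function of $\conv(W\gamma)$. We write $\lambda\preceq\gamma$ if $\lambda\in\conv(W\gamma)$ after both are conjugated into one $\frh_\bR$.

\begin{lemma}\label{lem-fixed}
Let $\gamma\in i\frk_0$ and $\lambda\in i\frt_0$. If $\langle\lambda,\xi\rangle\le h_\gamma(\xi)$ for all $\xi\in i\frt_0$, then $\lambda\preceq\gamma$.
\end{lemma}
\begin{proof}
Since $\theta\gamma=\gamma$, the function $h_\gamma$ is $\theta$-invariant. For $\xi\in\frh_\bR$ put $\xi'=\frac12(\xi+\theta\xi)$. Then $\langle\lambda,\xi\rangle=\langle\lambda,\xi'\rangle\le h_\gamma(\xi')\le h_\gamma(\xi)$.
\end{proof}

Highest weights refer to a fixed Cartan subalgebra $\frt^c$ of $\frk$ and a fixed positive system, with half sum $\rho_c$. For $\xi\in i\frk_0$ and an $\mathrm{ad}\,\xi$-stable subspace $\mathfrak v\subset\frg$, let $r_{\mathfrak v}(\xi)$ be half the sum of the positive eigenvalues of $\mathrm{ad}\,\xi$ on $\mathfrak v$. Then $h_\rho=r_\frk+r_\frp$ on $i\frk_0$, and $r_\frk(\xi)=\langle\rho_c,\xi\rangle$ for $\frk$-dominant $\xi$.

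\subsection{The Dirac operator}
To allow for disconnected $K$, take $S$ to be a spin module for $\frp_0\oplus\det\frp_0$, and let $\widetilde K$ be the resulting double cover of $K$. As a $\frk$-module, $S$ is a multiple of the usual spin module. It has an invariant positive form for which Clifford multiplication by $\frp_0$ is skew-adjoint.

Let $\beta_1,\dots,\beta_m$ represent the nonzero weights of $\frt^c$ on $\frp$ up to sign. The weights of $S$ and of $S^*$ are the sums $\frac12\sum\pm\beta_j$. Their convex hull is
$$\mathcal Z=\Big\{\sum c_j\beta_j : |c_j|\le\tfrac12\Big\},$$
and the largest eigenvalue of $\xi\in i\frk_0$ on $S$ is $r_\frp(\xi)$. Let $\mu_z$ be the projection of a weight $\mu$ to the center of $\frg$. By \cite[Theorem 6.7]{SV}, a $K$-type of highest weight $\mu$ is \textit{u-small} exactly when $\mu\in\mu_z+2\mathcal Z$, and then $\lambda_u(\mu)=\mu_z$.

\begin{definition}
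Let $E$ be a $\widetilde K$-type, and let $\pi$ be a $(\frg,K)$-module of finite length with a nondegenerate invariant Hermitian form. We write $\sig_E(\pi)$ for the number of positive minus the number of negative eigenvalues of the induced form on the finite-dimensional space $\Hom_{\widetilde K}(E,\pi\otimes S)$.
\end{definition}

The Dirac operator $D$ on $\pi\otimes S$ is self-adjoint and commutes with $\widetilde K$. Suppose $\pi$ has infinitesimal character $\Lambda$ and $E$ has highest weight $\eta$. Parthasarathy's formula says that $D^2$ acts on the $E$-isotypic component by $|\eta+\rho_c|^2-\langle\Lambda,\Lambda\rangle$; see \cite{HP}.

\begin{lemma}\label{lem-dirac}
If $|\re\Lambda|^2-|\im\Lambda|^2>|\eta+\rho_c|^2$, then $\sig_E(\pi)=0$.
\end{lemma}
\begin{proof}
We may assume that $E$ occurs in $\pi\otimes S$. The scalar above is then real, since $D$ is self-adjoint, so it equals $-c$ with $c>0$. Hence $\langle Dv,Dv'\rangle=-c\langle v,v'\rangle$ on the $E$-isotypic component. The form is therefore equivalent to its negative.
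\end{proof}

\subsection{Support of a module}\label{sec-support}
In this subsection and in Sections \ref{sec-hodge} and \ref{sec-FPP}, $G$ is as in Theorem \ref{thm-A}, and $K_\bC$ is the complexification of $K$. Let $\cB$ be the flag variety, and let $q_\beta:\cB\to\cB_\beta$ be the $\mathbb P^1$-fibration attached to a simple root $\beta$. Weights now belong to the abstract Cartan subalgebra. We normalize so that $\cO(\chi)$ is globally generated for dominant $\chi$, $\omega_\cB=\cO(-2\rho)$, and $\cD_\rho$ is the untwisted sheaf of differential operators. Let $\delta$ be the diagram involution induced by $\theta$.

An irreducible $\pi$ with real dominant $\Lambda$ equals $\Gamma(\cM)$ for a unique irreducible $K_\bC$-equivariant $\cD_\Lambda$-module $\cM$. It is the intermediate extension of a twisted connection $\cV$ on a $K_\bC$-orbit $Q\subset\cB$. For $x\in Q$, the Borel subalgebra $\frb_x$ contains a $\theta$-stable Cartan subalgebra $\frh_x$. Identifying $\frh_x$ with the abstract Cartan subalgebra, we may write $\theta|_{\frh_x}=w_Q\delta$ with $w_Q\in W$.

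\begin{definition}
The {\bf support} $\supp(\pi)$ is the set of simple roots occurring in a reduced expression of $w_Q$. The {\bf $\tau$-invariant} $\tau(\pi)=\tau(\cM)$ is the set of simple roots $\beta$ such that the twist of $\cM$ by some line bundle is pulled back along $q_\beta$.
\end{definition}

The set $\supp(\pi)$ is $\delta$-stable, since $\delta w_Q\delta=w_Q^{-1}$. Hence the parabolic subalgebra of type $\supp(\pi)$ containing $\frb_x$ is $\theta$-stable, and $\pi$ is induced from it in the weakly good range \cite[\S2.2]{DMB}. So the support of a fully supported module contains every simple root.

We use the following standard criterion \cite{Ka,Mi}. For $\Lambda'$ real dominant and $\cM'$ an irreducible $\cD_{\Lambda'}$-module,
\begin{equation}\label{eq-tau}
\Gamma(\cM')=0\iff\langle\Lambda',\alpha^\vee\rangle=0\ \text{ for some }\alpha\in\tau(\cM').
\end{equation}

\subsection{General strategy}
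\begin{enumerate}
\item[(I)] As in \cite{DMB}, we prove Theorem \ref{thm-A} by twisting the lowest Hodge piece by a line bundle $\cO(-\varpi)$. They use this twist to show that $\theta$ is not a scalar on the lowest piece. We show in addition that every section of the lowest piece factors through $\Gamma(\cO(\varpi))$ (Proposition \ref{prop-onto}). Letting $\frp$ act on that factor alone changes the sign of $\theta$ without raising the Hodge degree.
\item[(II)] For Theorem \ref{thm-B}, we send the continuous Langlands parameter to infinity, where Lemma \ref{lem-dirac} applies. Deformations of this kind appear in \cite{BC} and \cite[\S3.2]{W}, for $K$-types that avoid the other composition factors. Our $K$-types do occur in those factors. The point is that their contributions to $\sig_E$ vanish, by an induction like the one in \cite{V84}.
\item[(III)] For Theorem \ref{thm-C}, we choose $E$ so that $\sig_E$ involves only u-small $K$-types. This use of the spin module follows \cite[\S7]{SV}.
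\end{enumerate}

\section{The lowest Hodge piece}\label{sec-hodge}

Keep the notation of Section \ref{sec-support}. Let $\cF$ be the lowest nonzero piece of the Hodge filtration of $\cM$, and put $H=\Gamma(\cF)\subset\pi$. We need the following results of Davis and Vilonen.

\begin{theorem}\label{thm-hodge}\leavevmode
\begin{itemize}
\item[(a)] {\rm\cite[Theorem 4.3]{DV1}} Every lowest $K$-type of $\pi$ lies in $H$.
\item[(b)] {\rm\cite[Proposition 4.7]{DV1}} There is a nondegenerate $(\fru_0,K)$-invariant Hermitian form $\langle\ ,\ \rangle_c$ on $\pi$ that is positive definite on $H$.
\item[(c)] {\rm(See \cite[\S2.3]{DMB}.)} If $\pi$ is Hermitian, then $\delta\Lambda=\Lambda$, and the involution $\theta$ of $\cB$ lifts to an involution of $\cM$. The lift commutes with $K_\bC$ and preserves $\cF$, and $\theta(Zv)=\theta(Z)\theta(v)$ for $Z\in\frg$, $v\in\pi$.
\item[(d)] {\rm\cite[Theorem 1.6]{DV2}} Let $\chi$ be an integral weight such that $\Lambda+\chi$ is dominant and $\Gamma(\cM\otimes\cO(\chi))\ne0$. Then $\cF\otimes\cO(\chi)$ is globally generated.
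\end{itemize}
\end{theorem}

In case (c), the sesquilinear form $\langle\theta v,v'\rangle_c$ is $(\frg_0,K)$-invariant, so it is a multiple of the Hermitian form of $\pi$. Evaluating on a $\theta$-eigenvector in $H$ shows that the multiple is real. Therefore
\begin{equation}\label{eq-signs}
\text{the form of $\pi$ is definite, with opposite signs, on the two $\theta$-eigenspaces of $H$.}
\end{equation}

We next describe $\cF$ in terms of divisors. Choose a smooth projective $Y$ and a birational morphism $\varphi:Y\to\overline Q\subset\cB$ that is an isomorphism over $Q$, with $Y\setminus Q$ a simple normal crossing (snc) divisor. Call an $\bR$-divisor a \textit{boundary} if it has snc support and coefficients in $[0,1]$.

\begin{lemma}\label{lem-L}
There are a line bundle $L$ and a boundary $\Theta$ on $Y$ such that
$$\cF=\varphi_*L,\qquad L\sim_\bR K_Y+\Theta+\varphi^*(\Lambda+\rho).$$
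\end{lemma}
\begin{proof}
The stabilizer of $x\in Q$ in $K_\bC$ is an extension of an abelian group by a connected unipotent group, so $\cV$ has rank one. Its twist $\Lambda-\rho$ is real, and its local monodromy is unitary. Let $\overline\cV$ be its Deligne extension to $Y$, with residues $-\theta_i\in(-1,0]$ along the components $Y_i$ of $Y\setminus Q$. Put $\Theta=\sum\theta_iY_i$.

The lowest Hodge piece of an intermediate extension consists of the locally square integrable top forms \cite{Sa,SY}. In our case this says
$$\cF=\varphi_*(\omega_Y\otimes\overline\cV)\otimes\omega_\cB^{-1}.$$
So we take $L=\omega_Y\otimes\overline\cV\otimes\varphi^*\cO(2\rho)$. The residue formula gives $c_1(\overline\cV)=\varphi^*(\Lambda-\rho)+\Theta$. The components of $Y$ are unirational, so equality of real Chern classes implies $\bR$-linear equivalence.
\end{proof}

We use the vanishing theorem of Ambro and Fujino \cite[Theorem 6.3]{Fu}. Let $f:Z\to X$ be a morphism of projective varieties with $Z$ smooth, let $B$ be a boundary on $Z$, and let $N$ be a line bundle. If $N-K_Z-B$ is $\bR$-linearly equivalent to the pull-back of an ample $\bR$-divisor on $X$, then $H^i(X,f_*N)=0$ for $i>0$.

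The main result of this section is the following. Its proof adapts the classical method of restricting to the diagonal through a Bott--Samelson variety; see \cite{BK}.

\begin{proposition}\label{prop-onto}
Let $\varphi:Y\to\cB$ be a morphism from a smooth projective variety, let $\Theta$ be a boundary on $Y$, and let $\Lambda'$ be a real dominant weight. Let $L'$ be a line bundle with $L'\sim_\bR K_Y+\Theta+\varphi^*(\Lambda'+\rho)$, and suppose that $\cF'=\varphi_*L'$ is globally generated. Then for every dominant integral $\varpi$, the multiplication map
$$\Gamma(\cF')\otimes\Gamma(\cO(\varpi))\longrightarrow\Gamma(\cF'\otimes\cO(\varpi))$$
is surjective.
\end{proposition}
\begin{proof}
Fix a reduced expression $s_{\alpha_1}\cdots s_{\alpha_n}$ of the longest element of $W$. Writing $x_0=\varphi(y)$, put
$$Z=\{(y,x_1,\dots,x_n)\in Y\times\cB^n : q_{\alpha_i}(x_{i-1})=q_{\alpha_i}(x_i)\text{ for all }i\}.$$
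The projection $p:Z\to Y$ is an iterated $\mathbb P^1$-bundle, and $(p,x_n):Z\to Y\times\cB$ is birational. The divisors $\partial_i=\{x_{i-1}=x_i\}$ come from sections of the successive bundles. Hence $\partial=\sum\partial_i$ is snc relative to $Y$, and $Z_0=\bigcap\partial_i$ is a section of $p$.

On $\cB\times_{\cB_\alpha}\cB$, let $\Delta$ be the diagonal and $\omega_{\rm rel}$ the relative canonical bundle of the first projection. Then $\omega_{\rm rel}(\Delta)\cong\cO(\rho)\boxtimes\cO(-\rho)$, because both sides have degree $-1$ on the fibers and are trivial on $\Delta$. Multiplying these identities along the tower gives
$$K_Z+\partial\sim p^*K_Y+x_0^*\rho-x_n^*\rho .$$
So $\cL=p^*L'\otimes x_n^*\cO(\varpi)$ satisfies
\begin{equation}\label{eq-class}
\cL-(K_Z+\partial+p^*\Theta)\sim_\bR x_0^*\Lambda'+x_n^*(\varpi+\rho).
\end{equation}
Let $q:\cB\to\cP$ be the projection to the partial flag variety on which $\Lambda'$ is ample, and put $f=(q\circ x_0,x_n):Z\to\cP\times\cB$. The right side of \eqref{eq-class} is the pull-back under $f$ of an ample class.

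Let $b:Z'\to Z$ be the blow-up of $Z_0$, with exceptional divisor $e$, and let $\partial'$ be the strict transform of $\partial$. Since $Z_0$ has codimension $n$ and $\partial$ has multiplicity $n$ along it, we have $K_{Z'}+\partial'+e=b^*(K_Z+\partial)$. Also $B=\partial'+b^*p^*\Theta$ is a boundary. Thus $b^*\cL(-e)-K_{Z'}-B$ is the pull-back of \eqref{eq-class}. Since $b_*(b^*\cL(-e))=\cL\otimes\mathcal I_{Z_0}$, the vanishing theorem gives
\begin{equation}\label{eq-van}
H^1\big(\cP\times\cB,\ f_*(\cL\otimes\mathcal I_{Z_0})\big)=0.
\end{equation}

Birationality of $(p,x_n)$ gives $f_*\cL=q_*\cF'\boxtimes\cO(\varpi)$. Moreover $f_*(\cL|_{Z_0})=g_*(\cF'\otimes\cO(\varpi))$, where $g=(q,\mathrm{id}):\cB\to\cP\times\cB$ is a closed embedding. On global sections, the restriction map $f_*\cL\to f_*(\cL|_{Z_0})$ is the multiplication map in the statement. As $\cF'$ and $\cO(\varpi)$ are globally generated, this restriction is a surjection of sheaves. Its kernel is $f_*(\cL\otimes\mathcal I_{Z_0})$, so \eqref{eq-van} finishes the proof.
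\end{proof}

\section{Proof of the strong FPP conjecture}\label{sec-FPP}

\begin{proof}[Proof of Theorem \ref{thm-A}]
Let $\varpi$ be the sum of the fundamental weights attached to the set $\{\beta,\delta\beta\}$, so that $\delta\varpi=\varpi$. By Theorem \ref{thm-hodge}(c), both $\Lambda$ and $\tau(\pi)$ are $\delta$-stable. Hence $\delta\beta$ satisfies the same hypothesis as $\beta$, and $\Lambda'=\Lambda-\varpi$ is dominant.

\smallskip
\noindent\underline{Step 1: factoring sections.}
A simple root $\alpha$ orthogonal to $\Lambda'$ is either orthogonal to $\Lambda$, or lies in $\{\beta,\delta\beta\}$ and has $\langle\Lambda,\alpha^\vee\rangle=1$. In both cases $\alpha\notin\tau(\cM)$: in the first by \eqref{eq-tau}, and in the second by hypothesis. Twisting does not change the $\tau$-invariant, so \eqref{eq-tau} gives $\Gamma(\cM\otimes\cO(-\varpi))\neq0$.

By Theorem \ref{thm-hodge}(d), $\cF'=\cF\otimes\cO(-\varpi)$ is globally generated. Put $H'=\Gamma(\cF')$ and $F=\Gamma(\cO(\varpi))$. By Lemma \ref{lem-L}, Proposition \ref{prop-onto} applies to $L'=L\otimes\varphi^*\cO(-\varpi)$. So the multiplication map
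$$m:H'\otimes F\longrightarrow H$$
is surjective.

\smallskip
\noindent\underline{Step 2: a map out of $\frp\otimes V$.}
Let $G_{ad}$ be the complex adjoint group and $G_{sc}$ its simply connected cover. Since $\delta\varpi=\varpi$, the line bundle $\cO(\varpi)$ is equivariant for $G_{sc}\rtimes\langle\theta\rangle$. Let $\widehat K$ be the fiber product of this group and $K_\bC\times\langle\theta\rangle$ over $G_{ad}\rtimes\langle\theta\rangle$. It is a reductive group, and a finite cover of $K_\bC\times\langle\theta\rangle$. It acts on $H'$, $F$, $H$ and $\frg$. The map $m$ is $\widehat K$-equivariant, and so is the action map $\frg\otimes F\to F$, where the center of $\frg$ acts by zero.

A lowest $K$-type $V$ occurs once in $\pi$, and $V\subset H$ by Theorem \ref{thm-hodge}(a). So $\theta$ acts on $V$ by a sign $\epsilon$. By complete reducibility there is a $\widehat K$-map $\iota:V\to H'\otimes F$ with $m\iota=\mathrm{id}_V$. Define
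$$T:\frp\otimes V\longrightarrow H,\qquad T(\xi\otimes s)=m\big((1\otimes\xi)\,\iota(s)\big).$$
This map commutes with $K$ and $\theta$. Its image therefore lies in the $(-\epsilon)$-eigenspace of $\theta$ on $H$. In view of \eqref{eq-signs}, it remains to prove that $T\ne0$.

\smallskip
\noindent\underline{Step 3: non-vanishing.}
Take $0\ne s\in V$. By Lemma \ref{lem-L}, $s$ is a section of a line bundle on $Y$, so $s(x)\neq0$ at some $x\in Q$. Evaluation $F\to\cO(\varpi)_x$ is $\frb_x$-equivariant, and $\frh_x$ acts on the target by $\varpi$. Writing $\iota(s)=\sum s_j\otimes v_j$, we get for $\xi\in\frh_x\cap\frp$
$$T(\xi\otimes s)(x)=\sum_js_j(x)\,(\xi v_j)(x)=\varpi(\xi)\,s(x).$$
If $\varpi$ vanished on $\frh_x\cap\frp$, it would be fixed by $w_Q\delta$, hence by $w_Q$. But the stabilizer of $\varpi$ in $W$ is generated by simple reflections other than $s_\beta$, whereas $\beta\in\supp(\pi)$. So $\varpi(\xi)\ne0$ for some $\xi\in\frh_x\cap\frp$, and $T\neq0$.
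\end{proof}

\section{Proof of the convex hull inequality}

From now on $G$ is any group in the Harish-Chandra class. Fix a $\widetilde K$-type $E$ with highest weight $\eta$, and put $\gamma=\eta+\rho_c$. Another highest weight of $E$ gives a $U$-conjugate of $\gamma$.

We recall the Langlands classification; see \cite[Chapter IV]{BW}, \cite[Chapter 5]{Wa} and \cite{V84}. Let $P=MAN$ be a parabolic subgroup, $\sigma$ an irreducible tempered representation of $M$, and $\nu\in\fra^*$ with $\re\nu$ strictly dominant for $N$. The induced module $I(\sigma,\nu)$ has a unique irreducible quotient $J(\sigma,\nu)$. Every irreducible module arises in this way, from data unique up to conjugacy. Moreover:
\begin{itemize}
\item[(L1)] Every composition factor $J(\sigma',\nu')$ of the kernel of $I(\sigma,\nu)\to J(\sigma,\nu)$ has $|\re\nu'|<|\re\nu|$.
\item[(L2)] The Hermitian dual of $J(\sigma,\nu)$ has Langlands data $(\overline P,\sigma,-\overline\nu)$. So $J(\sigma,\nu)$ is Hermitian exactly when some $w\in N_K(A)$ carries $(P,\sigma,\nu)$ to $(\overline P,\sigma,-\overline\nu)$. The form is then given by the standard intertwining integral.
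\item[(L3)] There is a parabolic subgroup $M_1A_1N_1\subset P$ of $G$ such that $\sigma$ embeds in a representation unitarily induced from a discrete series $\sigma_1$ of $M_1$.
\end{itemize}
Let $\lambda$ be the Harish-Chandra parameter of $\sigma_1$. The infinitesimal character $\Lambda$ of $J(\sigma,\nu)$ satisfies
\begin{equation}\label{eq-norm}
\re\Lambda=\lambda+\re\nu,\qquad|\re\Lambda|^2=|\lambda|^2+|\re\nu|^2 .
\end{equation}
There are finitely many conjugacy classes of $M_1$, and for each of them $\lambda$ lies in a translate of a lattice. So $|\lambda|$ takes only finitely many values below any given bound.

We begin with two lemmas.

\begin{lemma}\label{lem-temp}
If $E$ occurs in $I(\sigma,\nu)\otimes S$, then $\lambda\preceq\gamma$.
\end{lemma}
\begin{proof}
Write $\mathfrak m_1=\frk_1+\frp_1$, and let $\frt_1\subset\frk_1$ be a compact Cartan subalgebra of $\mathfrak m_1$. As a $K$-module, $I(\sigma,\nu)$ embeds in $\mathrm{Ind}_{K\cap M_1}^K\sigma_1$. By Frobenius reciprocity, some $\frk_1$-type of $\sigma_1$ occurs in $E\otimes S^*$. It lies in a discrete series of the identity component of $M_1$, whose parameter we may take to be $\lambda$.

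Use the positive system of $(\mathfrak m_1,\frt_1)$ defined by $\lambda$. The highest weight $\mu$ of our $\frk_1$-type equals $\lambda+\rho(\frp_1)-\rho(\frk_1)$ plus a sum of positive roots; see \cite[Theorem 9.20]{Kn} and \cite[\S6.7]{Wa}. Hence for dominant $\xi\in i\frt_{1,0}$,
\begin{equation}\label{eq-lower}
\langle\mu,\xi\rangle\ge\langle\lambda,\xi\rangle+r_{\frp_1}(\xi)-r_{\frk_1}(\xi).
\end{equation}
Conjugating $\xi$ into the dominant chamber of $\frt^c$ shows that its eigenvalues on $E$ are at most $h_\gamma(\xi)-r_\frk(\xi)$. Its eigenvalues on $S^*$ are at most $r_\frp(\xi)$. Since $\mu$ is a weight of $E\otimes S^*$,
\begin{equation}\label{eq-upper}
\langle\mu,\xi\rangle\le h_\gamma(\xi)+r_\frp(\xi)-r_\frk(\xi).
\end{equation}
The maps $Z\mapsto Z\pm\theta Z$ identify the $\frt_1$-module $\mathfrak n_1$ with $\frk/\frk_1$ and with $\frp/(\frp_1+\fra_1)$. So $r_\frp-r_\frk=r_{\frp_1}-r_{\frk_1}$ on $i\frt_{1,0}$.

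Comparing \eqref{eq-lower} with \eqref{eq-upper} gives $\langle\lambda,\xi\rangle\le h_\gamma(\xi)$ for dominant $\xi$. The same holds for all $\xi\in i\frt_{1,0}$, because $\lambda$ is dominant and $h_\gamma$ is invariant under $W(\mathfrak m_1,\frt_1)$. Now apply Lemma \ref{lem-fixed} to the Cartan subalgebra $\frt_1+\fra_1$.
\end{proof}

\begin{lemma}\label{lem-length}
Let $X$ have finite length and a nondegenerate invariant Hermitian form. If $\sig_E$ vanishes on every Hermitian composition factor of $X$, then $\sig_E(X)=0$.
\end{lemma}
\begin{proof}
Use induction on the length, and let $X_1\subset X$ be irreducible. If the form is nondegenerate on $X_1$, then $\sig_E(X)=\sig_E(X_1)+\sig_E(X_1^\perp)$. Otherwise $X_1$ is isotropic, and $\sig_E(X)=\sig_E(X_1^\perp/X_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-B}]
Call an irreducible Hermitian module \textit{bad} if $\re\Lambda\not\preceq\gamma$ and $\sig_E\ne0$. We must show that there are no bad modules. By Lemma \ref{lem-temp}, a bad module has $\lambda\preceq\gamma$, hence $|\lambda|\le|\gamma|$. So if bad modules exist, there is one, say $J(\sigma,\nu)$, with $|\lambda|$ maximal. By \eqref{eq-norm}, it has $\re\nu\ne0$.

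For $t>0$ put
$$\nu_t=t\re\nu+i\im\nu,\qquad I_t=I(\sigma,\nu_t),\qquad J_t=J(\sigma,\nu_t),$$
and let $\Lambda_t$ be the infinitesimal character of $I_t$. The element $w$ in (L2) works for all $t$, so every $J_t$ is Hermitian. Comparing $J_t$ with its Hermitian dual shows that $\lambda+t\re\nu$ and $\lambda-t\re\nu$ are $W$-conjugate. For $t\geq1$, the weight $\lambda+\re\nu$ lies on the segment joining these two. Therefore $\re\Lambda_1\preceq\re\Lambda_t$, and
\begin{equation}\label{eq-out}
\re\Lambda_t\not\preceq\gamma\qquad\text{for all }t\ge1 .
\end{equation}

Realize all the $I_t$ on one space of functions on $K$. The intertwining integral gives invariant forms on $I_t$, real analytic in $t>0$, whose radicals are the kernels of $I_t\to J_t$. They are Hermitian after multiplication by an analytic scalar of modulus one. Give $J_t$ the induced form.

Fix $t\geq1$, and consider the Jantzen filtration $I_t=I^0\supset I^1\supset\cdots$ of \cite[\S3]{V84}. Here $I^0/I^1=J_t$, and each $I^j/I^{j+1}$ carries a nondegenerate invariant Hermitian form. Only finitely many $K$-types enter $\sig_E$, so for small $\varepsilon>0$ the signature formula of \cite[\S3]{V84} gives
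\begin{equation}\label{eq-jantzen}
\sig_E(J_{t\pm\varepsilon})=\sig_E(J_t)+\sum_{j\ge1}(\pm1)^j\sig_E(I^j/I^{j+1}).
\end{equation}

Let $J'$ be a Hermitian composition factor of $I^1$, with discrete parameter $\lambda'$. It has infinitesimal character $\Lambda_t$, so (L1) and \eqref{eq-norm} give $|\lambda'|>|\lambda|$. By maximality, $J'$ is not bad. Together with \eqref{eq-out}, this forces $\sig_E(J')=0$. By Lemma \ref{lem-length}, every term of the sum in \eqref{eq-jantzen} is zero.

Thus $\sig_E(J_t)$ is locally constant on $[1,\infty)$, hence constant. As $t\to\infty$, the norm $|\re\Lambda_t|$ tends to infinity while $|\im\Lambda_t|$ is fixed. So $\sig_E(J_t)=0$ for large $t$ by Lemma \ref{lem-dirac}. This contradicts $\sig_E(J_1)\ne0$.
\end{proof}

\begin{example}
Let $G$ be a suitable finite cover of $Sp(4,\bR)$, and let $\pi$ be the irreducible lowest weight module with lowest $K$-type $(k,k)$, where $k=-\frac74$. Its $K$-types are $(k+2a,k+2b)$ with $a\ge b\ge0$. Their signs are those of the products of rising factorials $(k)_a(k-\frac12)_b$ \cite{FK}.

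Take $\eta=(\frac{19}4,\frac34)$. Then $\gamma=(\frac{21}4,\frac14)$, and $\Lambda$ is conjugate to $(\frac{15}4,\frac{11}4)$. Since $|\gamma|>|\Lambda|$, the Dirac inequality gives no information about $E$. However $\Lambda\not\preceq\gamma$, as one sees by adding the two coordinates. The $K$-types contributing to $\sig_E(\pi)$ have $(a,b)=(3,1),(4,1),(3,2),(4,2)$. Their signs are $-,-,+,+$, in agreement with Theorem \ref{thm-B}.
\end{example}

\section{Proof of the Salamanca-Riba--Vogan conjecture}

We need the following theorem of Kumar \cite{Ku} and Mathieu \cite{Ma}. If $\mu_1$ and $\mu_2$ are extremal weights of irreducible $\frk$-modules, then the irreducible module with extremal weight $\mu_1+\mu_2$ occurs in their tensor product.

\begin{lemma}\label{lem-small}
Let $V$ be a u-small $K$-type with highest weight $\mu$. Then $V\otimes S$ contains an irreducible $\frk$-module all of whose weights lie in $\mu_z+\mathcal Z$.
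\end{lemma}
\begin{proof}
Among the expressions $\mu-\mu_z=\sum c_j\beta_j$ with $|c_j|\le1$, choose the one minimizing $\sum c_j^2$. The constraints are linear, so there is a Lagrange multiplier $\xi\in i\frt^c_0$. That is, $(c_j)$ minimizes $\sum(\frac12c_j^2-c_j\langle\beta_j,\xi\rangle)$ over the cube $[-1,1]^m$. Hence $c_j$ is the point of $[-1,1]$ nearest to $\langle\beta_j,\xi\rangle$.

Choose a generic $\xi'$ close to $\xi$, and change the signs of the pairs $(c_j,\beta_j)$ so that all $\langle\beta_j,\xi'\rangle>0$. Then $0\le c_j\le1$ for all $j$. The weight $-\frac12\sum\beta_j$ is the unique weight of $S$ on which $\xi'$ is smallest, so it is extremal in a $\frk$-constituent of $S$. Therefore $V\otimes S$ has a $\frk$-constituent with extremal weight
$$\mu-\tfrac12\sum\beta_j=\mu_z+\sum(c_j-\tfrac12)\beta_j\in\mu_z+\mathcal Z .$$
Since $\mu_z+\mathcal Z$ is convex and stable under $W(\frk,\frt^c)$, it contains every weight of this constituent.
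\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-C}]
Let $V$ be a u-small $K$-type of $\pi$ with highest weight $\mu$, and suppose that $\re\Lambda\notin\mu_z+\conv(W\rho)$. Let $E_0$ be the $\frk$-module given by Lemma \ref{lem-small}, with highest weight $\eta$. Choose a $\widetilde K$-type $E$ of $V\otimes S$ that contains a copy of $E_0$.

For $\frk$-dominant $\xi\in i\frt_0^c$ we have
$$\langle\eta+\rho_c-\mu_z,\xi\rangle\le r_\frp(\xi)+r_\frk(\xi)=h_\rho(\xi).$$
As $\eta+\rho_c-\mu_z$ is $\frk$-dominant, the outer inequality holds for all $\xi\in i\frt_0^c$. Lemma \ref{lem-fixed} now gives
$$\conv(W(\eta+\rho_c))\subset\mu_z+\conv(W\rho).$$
By Theorem \ref{thm-B}, $\sig_E(\pi)=0$. The space $\Hom_{\widetilde K}(E,\pi\otimes S)$ is nonzero by the choice of $E$, so the form on it is indefinite.

If a $K$-type $V'$ contributes to this space, then $V'$ shares a $\frk$-constituent with $E_0\otimes S^*$. It thus has a highest weight in $\mu_z+2\mathcal Z$, and is u-small. The form on $S$ is positive, so the form on $\pi$ cannot be definite on the sum of its u-small isotypic components.
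\end{proof}

\end{document}
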